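\documentclass[12pt]{article}
\usepackage[reqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\par\smallskip}
\numberwithin{equation}{section}

\title{On the blowup rate of radial solutions of the supercritical semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}{\small
{\bfseries Abstract.}
We study positive radial solutions of
\[
u_t=\Delta u+u^p,\quad |x|<R,\ t<T,
\]
in dimensions $N\ge3$, without imposing a boundary condition. For $p$ between the Sobolev exponent $p_S$ and the Joseph--Lundgren exponent $p_{JL}$, Matano and Merle proved that radial solutions of the Dirichlet problem blow up only at the self-similar rate. We show that the local picture is different. For every $p>p_S$ there are radially decreasing solutions, with $C^\infty$ boundary values, whose blowup at the origin is of type II. Their maximum can be prescribed: it can equal $\exp(C/(T-t))$, grow faster than any given function, or oscillate. Any closed set can be the set of singular times. Conversely, for $p_S<p<p_{JL}$ we prove a sharp gap theorem. Either the blowup is of type I, or the final profile is exactly the singular steady state and the maximum is at least $\exp(cR^2/(T-t))$.}
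\end{quote}

{\emph{Key words}: Semilinear heat equation, type-II blowup, singular steady state, shooting techniques, Carleman estimates}

{\emph{AMS Classification:} 35K57, 35B44, 35C06, 35B60}

\tableofcontents

\section{Introduction}\label{intro}

This paper is concerned with the singularities of positive radial classical solutions of
\begin{equation}\label{eq:sh}
u_t=\Delta u+u^p,\quad x\in B_R:=\{x\in\R^N:|x|<R\},
\end{equation}
where $N\ge3$ and $p>1$. Blowup at time $T$ is said to be of \emph{type I} if $(T-t)^{1/(p-1)}u$ stays bounded, and of \emph{type II} otherwise. The relevant critical exponents are
\[
p_S:=\frac{N+2}{N-2},\qquad
p_{JL}:=\begin{cases}1+\dfrac4{N-4-2\sqrt{N-1}}&\text{if }N>10,\\ \infty&\text{if }N\le10.\end{cases}
\]
For $p>p_S$, equation \eqref{eq:sh} has the singular steady state
\[
\phi_\infty(x):=L|x|^{-m},\qquad m:=\frac2{p-1},\quad L^{p-1}:=m(N-2-m).
\]

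Radial type-I blowup is governed by bounded backward self-similar profiles. Pol\'a\v cik and Quittner \cite{PQ1} proved that these form a discrete set, which is infinite for $p_S<p<p_{JL}$. There is one more self-similar profile, namely $\phi_\infty$, and it is the one associated with radial type-II blowup \cite{MM09}. To complete the description of radial singularities one has to know when this last profile occurs, and at what rate.

Let us recall what is known. If $p<p_S$, type-II blowup is impossible \cite{GK87}. For positive solutions this is a purely local fact, valid irrespective of boundary values \cite{PQS,Qu}. If $p\ge p_{JL}$, there are type-II solutions whose rates are powers of $T-t$, up to logarithms \cite{HV,Co,Se}. In the range $p_S<p<p_{JL}$, Matano and Merle \cite{MM04,MM09} excluded radial type-II blowup for the Dirichlet problem in a ball and, under assumptions on the data, for the Cauchy problem; see also \cite{Mi}. The type-II examples known in this range are nonradial. Del Pino, Musso, Wei and their coauthors \cite{DMW,DLMWZ,DMWZ} found solutions concentrating on spheres, for exponents that are critical in a lower dimension. Quittner and Souplet \cite{QS26} recently constructed, for every $p>p_S$, nonradial solutions whose $L^\infty$ norm oscillates and whose blowup can be arbitrarily singular.

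It is natural to ask whether the theorem of Matano and Merle is local, as its subcritical counterpart is. In other words, is every interior singularity of a positive radial solution of type I when $p_S<p<p_{JL}$? We show that the answer is negative, and we find the slowest possible type-II rate.

Let $J\subset\R$ be open and $K>0$. We call a real analytic function $h:J\to[K,\infty)$ \emph{$K$-admissible} if, for each $t\in J$, its Taylor series at $t$ converges in the complex disk $|t'-t|<K/h(t)$ and its sum is bounded there in modulus by $2h(t)$. Examples are $2K/(T-t)$ on $(T-2,T)$, and $(T-t)^{-\beta}$ with $\beta>1$ on a left neighborhood of $T$.

\begin{theorem}\label{thm:exist}
Let $p>p_S$. There are constants $K\ge1$ and $c>0$, depending only on $N$ and $p$, for which the following statements hold.
\begin{itemize}
\item[(i)] For each $K$-admissible function $h$ on $J$, equation \eqref{eq:sh} has a positive radial solution $u\in C^\infty(\bar B_1\times J)$, decreasing in $|x|$, such that
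\[
\|u(\cdot,t)\|_\infty=u(0,t)=e^{h(t)}\quad(t\in J).
\]
Moreover, $u\le C(N,p)\phi_\infty$, and for any $\delta>0$ and any derivative $\partial^\alpha$ in $(x,t)$,
\begin{equation}\label{eq:flat}
|\partial^\alpha(u-\phi_\infty)|\le C(N,p,\delta,\alpha)\,e^{-ch(t)}\quad(\delta\le|x|\le1,\ t\in J).
\end{equation}
\item[(ii)] Let $\psi:\R\to[0,1]$ be any $1$-Lipschitz function and $Z:=\psi^{-1}(0)$. Equation \eqref{eq:sh} has a positive, radially decreasing distributional solution on $B_1\times\R$ which is of class $C^\infty$ on $(\bar B_1\times\R)\setminus(\{0\}\times Z)$ and satisfies
\[
u(\cdot,t)=\phi_\infty\quad(t\in Z),\qquad
\frac{8K}{\psi(t)}\le\log\|u(\cdot,t)\|_\infty\le\frac{80K}{\psi(t)}\quad(t\notin Z).
\]
\end{itemize}
\end{theorem}

Thus single-point type-II blowup occurs for every supercritical exponent in every dimension $N\ge3$. The boundary values are smooth up to and beyond the blowup time. By \eqref{eq:flat}, they can be taken as close to the constant $L$ as we wish in any $C^k$ norm.

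Any continuous positive function on $(-\infty,T)$ has a positive $1$-Lipschitz minorant tending to zero at $T$. Hence the blowup can be faster than any given rate. A suitable $\psi$ makes the maximum oscillate between $\exp(C/(T-t))$ and arbitrarily large values. The choice $\psi=\min\{1,\operatorname{dist}(\cdot,Z)\}$ realizes any closed set $Z$, for instance an interval or a Cantor set, as the set of singular times. This is in contrast with the immediate regularization known for the Dirichlet problem \cite{FMP}.

Our second theorem says that, below $p_{JL}$, nothing lies between the type-I rate and the slowest rate in Theorem \ref{thm:exist}.

\begin{theorem}\label{thm:gap}
Let $p_S<p<p_{JL}$. There is $c_*=c_*(N,p)>0$ with the following property. Let $u$ be any positive radial solution of \eqref{eq:sh} on $B_R\times(0,T)$ and set $M(t):=\max_{|x|\le R/2}u(x,t)$. Then one of the following statements holds.
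\begin{itemize}
\item[(i)] $\limsup_{t\to T}(T-t)^{1/(p-1)}M(t)<\infty$.
\item[(ii)] $u(\cdot,t)\to\phi_\infty$ in $C_{loc}(B_R\setminus\{0\})$ as $t\to T$, and
\begin{equation}\label{eq:gap}
\liminf_{t\to T}\,(T-t)\log M(t)\ge c_*R^2.
\end{equation}
\end{itemize}
\end{theorem}

Taking $h=2K/(T-t)$ in Theorem \ref{thm:exist} and rescaling, we get a solution on $B_R$ with $(T-t)\log M(t)\to2KR^2$. So \eqref{eq:gap} is optimal up to the value of $c_*$. As a by-product, we obtain the Matano--Merle theorem in $\R^N$ with no assumption on the positive radial solution.

\begin{corollary}\label{co:cauchy}
If $p_S<p<p_{JL}$, every positive radial solution of $u_t=\Delta u+u^p$ on $\R^N\times(0,T)$ satisfies $\limsup_{t\to T}(T-t)^{1/(p-1)}\|u(\cdot,t)\|_\infty<\infty$.
\end{corollary}

We stress that the solutions in Theorem \ref{thm:exist} have time-dependent boundary values. By \cite{MM04} and Corollary \ref{co:cauchy}, radial type-II solutions with $p_S<p<p_{JL}$ exist neither for the homogeneous Dirichlet problem nor for the Cauchy problem. We make no claim about nonradial solutions of these two problems. Theorem \ref{thm:exist} does show that no local argument can establish type-I blowup for them, for any $p>p_S$.

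The proof of Theorem \ref{thm:exist} is by shooting from $r=0$, with the whole function $u(0,\cdot)$ as the shooting parameter. Solving the heat equation sideways is a classical idea \cite{Ty}, which is also used in control theory \cite{LMR,LR}. The difficulty here is to reach a fixed radius although $u(0,t)\to\infty$. We expand around a concentrating steady state and use its analyticity in a \emph{sector} of the variable $\log r$. Its convergence to $\phi_\infty$ then compensates for the growth caused by the sideways evolution.

In the proof of Theorem \ref{thm:gap}, the final profile is identified by adapting the intersection argument of \cite{MM04}. Two Carleman estimates, in the spirit of \cite{Es,ESS} and \cite{SS}, then confine $u-\phi_\infty$ to a ball of radius $O(T-t)$. In that ball the energy has to dissipate at a rate of order $(T-t)^{-2}$, which leads to \eqref{eq:gap}.

Section \ref{prelim} collects notation and known facts. Theorem \ref{thm:exist} is proved in Section \ref{proof1}. Section \ref{proof2} contains the proofs of Theorem \ref{thm:gap} and Corollary \ref{co:cauchy}.

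\section{Notation and preliminaries}\label{prelim}

From now on $p>p_S$, and radial functions are viewed as functions of $r=|x|$. We put
\[
a:=\frac1{p-1}=\frac m2,\qquad\kappa:=a^a,\qquad\sigma:=\frac{N-2}2-m>0,\qquad D:=r\partial_r .
\]
In terms of $v:=r^mu$, equation \eqref{eq:sh} reads
\begin{equation}\label{eq:v}
D^2v+2\sigma Dv+v^p-L^{p-1}v=r^2v_t .
\end{equation}
Let $Q$ be the radial steady state with $Q(0)=1$. The function $V(\xi):=e^{m\xi}Q(e^\xi)$ solves
\begin{equation}\label{eq:V}
V''+2\sigma V'+V^p-L^{p-1}V=0 .
\end{equation}
The following facts can be found in \cite[Section 9]{QS}. One has $Q>0$ and $Q'<0$ on $(0,\infty)$, and $(V,V')\to(L,0)$ as $\xi\to\infty$. The roots of $\lambda^2+2\sigma\lambda+(p-1)L^{p-1}=0$ have negative real parts, so the convergence is exponential. If $p<p_{JL}$, the roots are not real and $Q-\phi_\infty$ changes sign infinitely many times.

We will use the following universal estimate and properties of the zero number.

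\begin{lemma}\label{le:univ}
There is $C=C(N,p)$ such that any positive radial solution on $B_R\times(T_0,T)$ satisfies
\[
u+|u_r|^{2/(p+1)}\le Cd^{-m},\qquad d:=\min\{r,\,R-r,\,\sqrt{t-T_0},\,\sqrt{T-t}\}.
\]
\end{lemma}

This is \cite[Proposition 2.1]{PQ2}. It is stated there for $R=\infty$, $T_0=-\infty$, but the proof (doubling and the one-dimensional Liouville theorem of \cite{PQS}) involves only the parabolic distance $d$ and applies without change.

\begin{lemma}[{\cite{CP}, \cite[Proposition 2.4]{PQ2}}]\label{le:zero}
Let $Y$ be a radial solution of $Y_t=\Delta Y+qY$ on $\bar B_{r_1}\times[t_1,t_2)$, with $q$ locally bounded and $Y(r_1,t)\ne0$ for all $t$. For $t>t_1$, the number of zeros of $Y(\cdot,t)$ in $(0,r_1)$ is finite and nonincreasing. For each $t'>t_1$, $Y(0,\cdot)$ has only finitely many zeros in $[t',t_2)$. The first assertion also holds for $Y=u-\phi_\infty$, where $u$ is a positive radial solution of \eqref{eq:sh}.
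\end{lemma}

Let now $u$ be a positive radial solution on $B_1\times(T_0,0)$. We call $r_1\in(0,1)$ \emph{regular} if $u$ is bounded near $(r_1,0)$. In that case $u$ extends, near $r_1$, to a smooth positive function up to $t=0$.

\begin{lemma}\label{le:radii}
If $r_1\in(0,1)$ is not regular, then at $r=r_1$ one has
\[
|t|^au\to\kappa,\qquad|t|^{a+1}u_t\to\kappa^p,\qquad|t|^{a+1/2}u_r\to0\quad\text{as }t\to0 .
\]
\end{lemma}

\begin{proof}
Let $r_k\to r_1$ and $t_k\to0$. By Lemma \ref{le:univ}, a subsequence of $|t_k|^au(r_k+|t_k|^{1/2}\xi,|t_k|t)$ converges in $C^{2,1}_{loc}$ to a solution of the one-dimensional equation on $\R\times(-\infty,0)$ with values in $[0,C|t|^{-a}]$. By the Liouville theorem of \cite{MZ}, the limit is $0$ or $\kappa(T_*-t)^{-a}$ with $T_*\ge0$. Therefore $\omega:=|t|^au$ satisfies
\[
\omega\le\kappa+o(1),\qquad|t|^{1/2}\omega_r=o(1),\qquad|t|\omega_t=\omega^p-a\omega+o(1)
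\]
as $(r,t)\to(r_1,0)$. If $\omega(r_1,t)\to\kappa$, the assertion follows.

Otherwise, given a small $\eta>0$, the last relation shows that $\omega(r_1,t')<\eta$ at some $t'$ as close to $0$ as we wish. The same inequality holds at time $t'$ for $r$ near $r_1$. It persists for $t>t'$, since $\omega_t<0$ where $\omega=\eta$. For small $\eta$ this makes $r_1$ regular, by \cite[Theorem 2.1]{GK89}.
\end{proof}

\section{Shooting from $r=0$ and the proof of Theorem \ref{thm:exist}}\label{proof1}

In this section, $C$ and $c$ are positive constants depending only on $N$ and $p$. In particular, they do not depend on $K$. Set $\eta:=h/m$. We look for $u$ in the form
\begin{equation}\label{eq:ansatz}
u=r^{-m}V(\xi)(1+w)=e^{h(t)}Q(e^{\eta(t)}r)(1+w),\qquad\xi:=\log r+\eta(t).
\end{equation}
With $b:=V'/V$, equation \eqref{eq:v} becomes
\begin{equation}\label{eq:w}
D^2w+2(\sigma+b)Dw+V^{p-1}\big((1+w)^p-1-w\big)=r^2\big(w_t+\eta'b(1+w)\big).
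\end{equation}
We solve it by a series
\begin{equation}\label{eq:series}
w(r,t)=\sum_{j\ge1}r^{2j}w_j(\xi,t).
\end{equation}
On the $j$-th coefficient, $D$ acts as $\partial_\xi+2j$, and the time derivative at fixed $r$ acts as $\partial_t+\eta'\partial_\xi$. Thus we need
\begin{equation}\label{eq:rec}
\big((\partial_\xi+2j)^2+2(\sigma+b)(\partial_\xi+2j)+(p-1)V^{p-1}\big)w_j=f_j,
\end{equation}
where $f_1:=\eta'b$ and, for $j\ge2$,
\begin{equation}\label{eq:fj}
f_j:=(\partial_t+\eta'\partial_\xi+\eta'b)w_{j-1}
-V^{p-1}\sum_{l=2}^j\binom pl\sum_{j_1+\dots+j_l=j}w_{j_1}\cdots w_{j_l}.
\end{equation}
Let $G(\xi,\xi')$ be the solution of
\begin{equation}\label{eq:G}
G_{\xi\xi}+2(\sigma+b)G_\xi+(p-1)V^{p-1}G=0,\qquad G=0,\ G_\xi=1\ \text{ at }\xi=\xi'.
\end{equation}
A solution of \eqref{eq:rec} is given by
\begin{equation}\label{eq:wj}
w_j(\xi,t)=\int_{-\infty}^\xi G(\xi,\xi')e^{-2j(\xi-\xi')}f_j(\xi',t)\,d\xi'.
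\end{equation}
To estimate these functions we move to the complex domain.

\subsection{The steady state in a sector}

For complex $\xi$ write $\xi_+:=\max\{\Rea\xi,0\}$.

\begin{lemma}\label{le:sector}
There are $\gamma\in(0,1/4]$ and $c_0\in(0,1)$ such that $V$ extends to a holomorphic function without zeros on $\mathcal S:=\{|\Ima\xi|<c_0(1+\xi_+)\}$, the function $V^{p-1}$ is bounded on $\mathcal S$, and
\begin{equation}\label{eq:Vdecay}
|V-L|+|b|\le Ce^{-\gamma\xi_+}\quad(\xi\in\mathcal S).
\end{equation}
If $\xi'$ and $\xi$ are joined in $\mathcal S$ by a graph over the real axis with slope at most $c_0$ in modulus, and $d:=\Rea(\xi-\xi')\ge0$, then
\begin{equation}\label{eq:Gest}
|G(\xi,\xi')|\le Cd\,e^{d/4}.
\end{equation}
\end{lemma}

\begin{proof}
For large real $\xi$ we have $|V-L|+|V'|\le Ce^{-\gamma_0\xi}$ with some $\gamma_0>0$. Continue $V$ by solving \eqref{eq:V} along vertical lines. As long as $|V-L|\le L/2$, Gronwall's inequality gives
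\[
|V-L|+|V'|\le Ce^{-\gamma_0\Rea\xi+C_1|\Ima\xi|}.
\]
If $c_0\le\gamma_0/(2C_1)$, this yields the extension and \eqref{eq:Vdecay} for large $\Rea\xi$. Near $r=0$, $Q$ is a holomorphic function of $r^2$. This gives the extension for large $-\Rea\xi$, where $b\to m$ and $V^{p-1}\to0$. The remaining compact range is covered by making $c_0$ smaller.

Write \eqref{eq:G} as a first order system $Y'=A(\xi)Y$. As $\Rea\xi\to\pm\infty$ in $\mathcal S$, $A(\xi)$ converges to constant matrices $A_\pm$. The eigenvalues of $A_+$ have negative real parts, and those of $A_-$ are $0$ and $2-N$. Along a graph with slope $\beta$, the system has the matrix $(1+i\beta)A(\xi)$. If $c_0$ is small, then outside a bounded range of $\Rea\xi$ this is a small perturbation of $A_\pm$. Hence $|G|+|G_\xi|\le Ce^{d/4}$, and \eqref{eq:Gest} follows since $G(\xi',\xi')=0$.
\end{proof}

\subsection{Estimates of the coefficients}

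Fix $t\in J$, assume $K\ge m$, and set
\[
\eta_*:=\eta(t)\ge1,\qquad\varrho:=\frac K{2h(t)},\qquad\mu:=\frac{2\eta_*}\varrho=\frac{4m\eta_*^2}K .
\]
By admissibility and Cauchy's estimate, $|\eta'|\le\mu$ in the disk $|t'-t|<\varrho$. With $\varepsilon:=\gamma/8$, define
\[
\nu(\xi):=\min\{1+\varepsilon\xi_+,\ \mu\varrho\}\ge1,\qquad
\beta_j(\xi):=e^{-\gamma\xi_+}\prod_{i=1}^j\big(\min\{i,\nu(\xi)\}\big)^{-2}.
\]
These functions depend only on $\Rea\xi$. Since $\nu^n/n!\le e^\nu$ for all $n$, we have
\begin{equation}\label{eq:beta1}
e^{-\gamma\xi_+}\nu^{-2j}\le\beta_j\le e^{2-3\gamma\xi_+/4}\nu^{-2j}.
\end{equation}
Also, $\log\beta_j$ is a Lipschitz function of $\Rea\xi$, and
\begin{equation}\label{eq:beta2}
|(\log\beta_j)'|\le\gamma+2j\varepsilon/\nu .
\end{equation}
For $\theta\in(0,1]$ let
\[
\Sigma_\theta:=\{(\xi,t')\in\mathbb C^2:\ |\Ima\xi|<\theta c_0\nu(\xi),\ |t'-t|<\theta\varrho\}.
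\]
The factors $(1-\theta)^{-j}$ in the next lemma are used as in Nagumo's approach to the Cauchy--Kovalevskaya theorem, see \cite{Wa}.

\begin{lemma}\label{le:coef}
There are $c_1,A>0$, depending only on $N$ and $p$, such that the functions $w_j$ are holomorphic in $\Sigma_1$ and, for all $\theta\in(0,1)$,
\begin{equation}\label{eq:coef}
|w_j|\le B_j:=\frac{c_1}{j^2}\Big(\frac{A\mu}{1-\theta}\Big)^j\beta_j(\xi)\quad\text{in }\Sigma_\theta .
\end{equation}
\end{lemma}

\begin{proof}
First we show that if $f_j$ is holomorphic and $|f_j|\le\Lambda B_j$ in $\Sigma_\theta$, then
\begin{equation}\label{eq:inv}
|w_j|\le C\Lambda j^{-2}B_j\quad\text{in }\Sigma_\theta .
\end{equation}
Take the integral in \eqref{eq:wj} along the graph on which $\Ima\xi'/\nu(\xi')$ is constant. This graph stays in $\Sigma_\theta$ and its slope is at most $c_0$. By Cauchy's theorem, the integral is holomorphic in $(\xi,t')$. Put $d=\Rea(\xi-\xi')$. By \eqref{eq:Gest} and \eqref{eq:beta2}, the modulus of the integrand is at most
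\[
C\Lambda B_j(\xi)\,d\,e^{(1/4-2j+\gamma+2j\varepsilon)d}\le C\Lambda B_j(\xi)\,d\,e^{-jd}.
\]
This gives \eqref{eq:inv}.

We now argue by induction, with constants $C$ independent of $c_1$ and $A$. By \eqref{eq:Vdecay}, $|f_1|\le C\mu\beta_1\le CB_1/(Ac_1)$.

Let $j\ge2$, assume \eqref{eq:coef} for smaller indices, and take $(\xi,t')\in\Sigma_\theta$. Set $\theta':=\theta+(1-\theta)/j$, so that $(1-\theta')^{1-j}\le e(1-\theta)^{1-j}$. The polydisk centered at $(\xi,t')$ with the radii
\[
\tfrac14c_0(1-\theta)\min\{1,\nu/j\}\quad\text{and}\quad(1-\theta)\varrho/j
\]
is contained in $\Sigma_{\theta'}$. By \eqref{eq:beta2}, $\beta_{j-1}$ varies on it by at most a factor $C$. Since $j/\varrho\le\mu j/\nu$, Cauchy's estimates give
\[
|(\partial_t+\eta'\partial_\xi+\eta'b)w_{j-1}|\le\frac{C\mu}{1-\theta}\max\{1,j/\nu\}\,B_{j-1}\le\frac CA\,j^2B_j .
\]
In the last inequality we used $\beta_{j-1}=\min\{j,\nu\}^2\beta_j$ and $\max\{1,j/\nu\}\min\{j,\nu\}^2\le j^2$.

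To estimate the nonlinear terms, note that $\sum_{j_1+j_2=j}(j_1j_2)^{-2}\le16j^{-2}$, and that $3l/4\ge1$ for $l\ge2$. Using both inequalities in \eqref{eq:beta1}, we find
\begin{align*}
\sum_{j_1+\dots+j_l=j}|w_{j_1}\cdots w_{j_l}|
&\le\frac{16^{l-1}c_1^l}{j^2}\Big(\frac{A\mu}{1-\theta}\Big)^je^{2l-3l\gamma\xi_+/4}\nu^{-2j}\\
&\le e^2(16e^2c_1)^{l-1}B_j .
\end{align*}
The coefficients $\binom pl$ and the function $V^{p-1}$ are bounded. So if $16e^2c_1\le1/2$, the second term in \eqref{eq:fj} is at most $Cc_1B_j$ in modulus.

In view of \eqref{eq:inv}, for every $j\ge 1$ we obtain
\[
|w_j|\le C\Big(\frac1{Ac_1}+c_1\Big)B_j .
\]
Choosing first $c_1$ small and then $A$ large, we get \eqref{eq:coef}.
\end{proof}

For real arguments the path in \eqref{eq:wj} lies on the real axis. Hence $w_j$ is a real function on $\R\times J$ which does not depend on the base point $t$ fixed above.

\subsection{Completion of the proof}

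\begin{proof}[Proof of Theorem \ref{thm:exist}(i)]
Fix $t\in J$ and $r\in(0,1]$. Let $\xi=\log r+\eta_*$ and $\nu=\nu(\xi)$. If $c$ is small, then for all $(r',t')$ in the complex polydisk
\[
\mathcal P:=\{|r'-r|<cr,\ |t'-t|<c/\mu\},
\]
the point $(\log r'+\eta(t'),t')$ belongs to $\Sigma_{1/2}$, and its first component is within distance $c_0/2$ of $\xi$. By \eqref{eq:coef} and \eqref{eq:beta1}, the $j$-th term of \eqref{eq:series} is bounded on $\mathcal P$ by
\[
Ce^{-3\gamma\xi_+/4}q^j,\qquad q:=\frac{32A\mu r^2}{\nu^2}=\frac{128Am}K\,\frac{\eta_*^2r^2}{\nu^2}.
\]
We distinguish two ranges of $r$.
\begin{itemize}
\item If $r\ge e^{-\eta_*/2}$, then $\xi\ge\eta_*/2$. Hence $\nu\ge\varepsilon\eta_*/2$ and $q\le C/K$.
\item If $r\le e^{-\eta_*/2}$, then $q\le C\eta_*^2e^{-\eta_*}/K\le C/K$.
\end{itemize}
Thus $q\le1/2$ if $K$ is large. The series converges uniformly on $\mathcal P$, and in both ranges
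\begin{equation}\label{eq:west}
\sum_j|r'^{2j}w_j|\le C\min\{e^{-\gamma\eta_*/4},\ \mu r^2\}\quad\text{on }\mathcal P .
\end{equation}
As $\eta_*\ge K/m$, the right-hand side is less than $1/2$ for large $K$. We may therefore differentiate \eqref{eq:series} term by term and expand $(1+w)^p$ in the binomial series. By \eqref{eq:rec} and \eqref{eq:fj}, $w$ solves \eqref{eq:w}.

So \eqref{eq:ansatz} defines a positive solution for $0<r\le1$, $t\in J$, and $u\le C\phi_\infty$. By \eqref{eq:west}, $u$ extends continuously to $r=0$, with $u(0,t)=e^{h(t)}$. Since $N\ge3$, the line $r=0$ is removable for locally bounded solutions. Hence $u$ is smooth in $\bar B_1\times J$.

By Cauchy's estimate, $|Dw|$ is also bounded by the right-hand side of \eqref{eq:west}. Now
\[
\frac{Du}u=b-m+\frac{Dw}{1+w},\qquad m-b=-\frac{e^\xi Q'(e^\xi)}{Q(e^\xi)}\ge c\min\{1,e^{2\xi}\}.
\]
For $\xi\ge0$ we use $|Dw|\le Ce^{-\gamma\eta_*/4}$. For $\xi\le0$ we use $|Dw|\le C\mu r^2\le C\eta_*^2e^{-2\eta_*}e^{2\xi}$. In both cases $u_r<0$ if $K$ is large.

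Finally, let $r\ge\delta$. By \eqref{eq:Vdecay} and \eqref{eq:west}, $|u-\phi_\infty|\le C(\delta)e^{-\gamma\eta_*/4}$ on $\mathcal P$. Since $\mu\le C\eta_*^2$, Cauchy's estimates yield \eqref{eq:flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}(ii)]
On $J:=\R\setminus Z$ define
\[
h(t):=8K\int_\R\frac{ds}{d(t,s)},\qquad d(t,s):=(t-s)^2+\psi(s)^2 .
\]
The Lipschitz condition gives $\psi(t)^2\le2d(t,s)$. It also shows that the ratio of $d(t,s)$ to $(t-s)^2+\psi(t)^2$ lies in $[1/3,3]$. Consequently,
\[
8K/\psi\le h\le80K/\psi .
\]
For complex $t'$ with $|t'-t|\le\psi(t)/8$ we have
\[
|d(t',s)-d(t,s)|\le2|t'-t||t-s|+|t'-t|^2\le d(t,s)/2 .
\]
So $h$ is holomorphic in this disk and $|h(t')|\le2h(t)$. As $K/h\le\psi/8$ and $h\ge8K$, the function $h$ is $K$-admissible.

Let $u$ be given by statement (i) for $t\in J$, and set $u(\cdot,t):=\phi_\infty$ for $t\in Z$. Since $h\ge8K/\operatorname{dist}(t,Z)$, estimate \eqref{eq:flat} shows that, for $r>0$, $u-\phi_\infty$ is smooth and vanishes to infinite order at the times $t\in Z$. Thus $u$ is a smooth solution off $\{0\}\times Z$. Finally, $u\le Cr^{-m}$ and $m+2<N$. Cutting off a test function near $r=0$, we see that the equation holds in distributions on $B_1\times\R$.
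\end{proof}

\section{Solutions near $\phi_\infty$ and the proof of Theorem \ref{thm:gap}}\label{proof2}

Throughout this section $p_S<p<p_{JL}$. After scaling and a shift in time, we may assume that $u$ is a positive radial solution on $B_1\times(T_0,0)$. We suppose that statement (i) of Theorem \ref{thm:gap} fails:
\begin{equation}\label{eq:II}
\limsup_{t\to0}|t|^aM(t)=\infty,\qquad M(t)=\max_{r\le1/2}u(r,t).
\end{equation}

\subsection{The final profile}

\begin{proposition}\label{pr:profile}
Every $r\in(0,1)$ is regular, and $u(\cdot,0)=\phi_\infty$.
\end{proposition}

\begin{proof}
Suppose the conclusion is false. For $i=1,2$, the function
\[
Y_i:=mu+Du+2(t-i)u_t
\]
solves $Y_t=\Delta Y+pu^{p-1}Y$. We claim that there are $r_1,r_2\in(0,1)$, $i\in\{1,2\}$, and $t_1<0$ such that
\begin{equation}\label{eq:nonzero}
u(r_1,t)\ne\phi_\infty(r_1),\qquad Y_i(r_2,t)\ne0\qquad(t_1\le t<0).
\end{equation}
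If some radius is not regular, we take it for both $r_1$ and $r_2$ and use Lemma \ref{le:radii}. Otherwise $u(\cdot,0)\not\equiv\phi_\infty$, which provides $r_1$. If $Y_1(\cdot,0)$ and $Y_2(\cdot,0)$ both vanished identically, then $u(\cdot,0)$ would be a positive steady state of the form $\ell r^{-m}$, that is, $\phi_\infty$. This provides $r_2$ and $i$.

By Lemma \ref{le:zero}, the number of zeros of $u(\cdot,t)-\phi_\infty$ in $(0,r_1)$ stays bounded as $t\to0$. The same lemma gives $Y_i(0,t)\ne0$ for $t$ near $0$. Equivalently,
\[
g(t):=(i-t)^au(0,t)
\]
has a nonvanishing derivative near $t=0$, so it is monotone there.

Next let $\bar g(t):=|t|^{-a}+\max_{t_1\le s\le t}u(0,s)$, a nondecreasing function. We show that
\begin{equation}\label{eq:Mg}
M(t)\le C\bar g(t)\quad(t_1\le t<0).
\end{equation}
If not, for large $k$ let $t_k$ be the first time at which $M/\bar g=k$. Then $t_k\to0$ and $M\le M(t_k)$ on $[t_1,t_k]$. Put $\lambda_k:=M(t_k)^{-1/m}$. By Lemma \ref{le:univ}, $M(t_k)$ is attained at a radius not exceeding $C\lambda_k$. A subsequence of $\lambda_k^mu(\lambda_kr,t_k+\lambda_k^2t)$ therefore converges to a bounded nonnegative solution on $\R^N\times(-\infty,0]$. At $t=0$ this solution is nontrivial and vanishes at the origin, contrary to the strong maximum principle. Thus \eqref{eq:Mg} holds.

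By \eqref{eq:II} and \eqref{eq:Mg}, $u(0,\cdot)$ is unbounded. So $g$ is increasing near $0$, and $\limsup_{t\to0}|t|^ag(t)=\infty$. In other words, $y:=g^{1-p}$ is decreasing near $0$ and $\liminf_{t\to0}y(t)/|t|=0$.

Given $\epsilon\in(0,1/4)$, pick $s\in(-\epsilon,0)$ such that $y$ decreases on $[s,0)$ and $y(s)\le\epsilon^2|s|$. Let $t_\epsilon$ maximize $y(t)+\epsilon t$ over $[s,s/2]$. Comparing with $t=s/2$ gives $t_\epsilon\ge s/2-\epsilon|s|$. Hence
\begin{gather*}
y(t_\epsilon)\le\epsilon^2|s|\le4\epsilon^2\min\{t_\epsilon-s,\ |t_\epsilon|\},\\
y(t_\epsilon)\le y(t)\le y(t_\epsilon)+\epsilon(t_\epsilon-t)\quad(s\le t\le t_\epsilon).
\end{gather*}
Let $\lambda_\epsilon:=u(0,t_\epsilon)^{-1/m}$, so that $\lambda_\epsilon^2=(i-t_\epsilon)y(t_\epsilon)$. Consider the solutions $\lambda_\epsilon^mu(\lambda_\epsilon r,t_\epsilon+\lambda_\epsilon^2t)$ for $t\le0$. By \eqref{eq:Mg} and the relations above, they are uniformly bounded on sets exhausting $\R^N\times(-\infty,0]$. Along a sequence $\epsilon\to0$ they converge locally uniformly to a radial solution $\bar u$ with $\bar u(0,t)=1$ for all $t\le0$.

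Lemma \ref{le:zero}, applied to $\bar u-Q$ on short time intervals, shows that $\bar u\equiv Q$. Since $Q-\phi_\infty$ changes sign infinitely many times, the number of zeros of $u(\cdot,t_\epsilon)-\phi_\infty$ in $(0,r_1)$ is unbounded. This is a contradiction.
\end{proof}

The proof also shows how type-II solutions escape the argument of \cite{MM04}: for each $r_1$, the function $u(r_1,\cdot)-\phi_\infty(r_1)$ has zeros accumulating at the blowup time.

\subsection{Decay away from the origin}

Set $W:=r^{(N-1)/2}(u-\phi_\infty)$. By Lemma \ref{le:univ}, for $r\le3/4$ and $t$ near $0$,
\begin{equation}\label{eq:W}
W_t-W_{rr}=qW,\qquad|q|\le C(N,p)\,(r^{-2}+|t|^{-1}).
\end{equation}
By Proposition \ref{pr:profile}, away from $r=0$ the functions $q$ and $W$ are smooth up to $t=0$, and $W(\cdot,0)=0$. The equation then shows that $W$ vanishes to infinite order at $t=0$.

\begin{lemma}\label{le:flat}
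Let $0<\delta\le1/16$. For $t$ sufficiently close to $0$,
\[
|W|+|W_r|\le\exp\Big(-\frac\delta{200|t|}\Big)\quad(\delta\le r\le2\delta).
\]
\end{lemma}

It is essential below that the exponent is of order $\delta$ rather than $\delta^2$.

\begin{proof}
For a positive integer $\Gamma$ let $\omega(d,t):=|t|^{-\Gamma}e^{-d^2/(4|t|)}$. We use the following Carleman inequality (cp. \cite{Es}). If $f$ is smooth, compactly supported in $\R\times(-\infty,0]$, and vanishes to infinite order at $t=0$, then
\begin{equation}\label{eq:carl1}
\iint\omega(r-\tfrac14,t)f^2\,dr\,dt\le16\iint\omega(r-\tfrac14,t)\,t^2(f_t-f_{rr})^2\,dr\,dt .
\end{equation}
To verify it, put $y=(r-\frac14)/\sqrt{|t|}$, $s=-\log|t|$, $\Lambda=\Gamma/2-3/4$, and expand $e^{\Lambda s}f$ in Hermite polynomials in $y$. On the $n$-th coefficient, the operator $e^{\Lambda s}|t|(\partial_t-\partial_r^2)e^{-\Lambda s}$ acts as $\partial_s+n/2-\Lambda$. Since $|n/2-\Lambda|\ge1/4$, we get \eqref{eq:carl1}.

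Take $f=\chi(r)\chi_0(t)W$. Here $\chi=1$ on $[\delta/2,5/8]$ and $\chi$ is supported in $[\delta/4,3/4]$, while $\chi_0=1$ for $t\ge-t_2/2$ and $\chi_0=0$ for $t\le-t_2$. As $q$ is bounded on the support of $f$, the term $qf$ is absorbed by the left-hand side if $t_2$ is small. On the support of $\chi'$ we have $|r-\frac14|\ge d_0:=\frac14-\frac\delta2$. The maximum of $\omega(d,\cdot)$ equals $(4\Gamma/(ed^2))^\Gamma$ and is attained at $|t|=d^2/(4\Gamma)$. The term with $\chi_0'$ contributes at most $C(2/t_2)^\Gamma$. Thus, for large $\Gamma$,
\[
\iint\omega(r-\tfrac14,t)f^2\,dr\,dt\le C\Big(\frac{4\Gamma}{ed_0^2}\Big)^\Gamma,
\]
where $C$ depends on $u$ and $\delta$, but not on $\Gamma$.

Let $d_1:=\frac14-\frac{3\delta}4\ge\frac15$. Given $t$ near $0$, choose $\Gamma:=\lceil d_1^2/(4|t|)\rceil\ge1/(100|t|)$. For $t'\in[t-t^2,t]$ and $r\in[3\delta/4,3\delta]$ we have
\[
\omega(r-\tfrac14,t')\ge\omega(d_1,t')\ge c\,(4\Gamma/(ed_1^2))^\Gamma .
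\]
Since $d_1/d_0\le1-\delta$, it follows that
\[
\int_{t-t^2}^t\int_{3\delta/4}^{3\delta}W^2\,dr\,dt'\le C(1-\delta)^{2\Gamma}\le Ce^{-\delta/(50|t|)} .
\]
Interior parabolic estimates on cylinders of radius $|t|$ turn this into a pointwise bound for $W$ and $W_r$. They cost only a power of $|t|$, and the lemma follows.
\end{proof}

\subsection{The exponential lower bound}

We now prove \eqref{eq:gap}. Two large constants $K_1$, $K_2$, depending only on $N$ and $p$, will be chosen below, in this order. Put $\delta:=1/(2400K_2)$ and replace $u$ by $\delta^mu(\delta r,\delta^2t)$. Lemma \ref{le:univ} and \eqref{eq:W} are scale invariant, so they now apply for $r\le2$. By Lemma \ref{le:flat}, for $t$ near $0$,
\begin{equation}\label{eq:outer}
|W|+|W_r|\le C(\delta)\,e^{-12K_2/|t|}\quad(1\le r\le2).
\end{equation}

Let $\tau>0$ be small, depending on $u$, $K_1$, and $K_2$. Define
\begin{gather*}
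k:=\frac{K_2}\tau,\qquad\rho:=\frac{K_1}k,\qquad I:=\Big[-\frac{3\tau}2,-\frac\tau2\Big],\\
\vartheta(t):=-128k\,\frac{(t+\tau)^2}{\tau^2},\qquad\langle F\rangle:=\int_Ie^{2\vartheta(t)}F(t)\,dt .
\end{gather*}
In Steps 1--4, $C$ and $c$ depend only on $N$ and $p$.

Let $z:=r^mu-L$, so that $W=r^{\sigma+1/2}z$. Since $4\rho\le\sqrt\tau$, Lemma \ref{le:univ} gives
\begin{equation}\label{eq:zb}
|z|+|Dz|\le C\quad(0<r\le4\rho,\ t\in I).
\end{equation}
Take a cutoff $\zeta(r)$ with $\zeta=1$ on $[0,7\rho/2]$, $\zeta=0$ on $[4\rho,\infty)$, $0\le\zeta\le1$, and $|\zeta'|\le C/\rho$. Set $H:=z^2+(Dz)^2$ and
\begin{gather*}
P(t):=\int_0^{4\rho}r^{2\sigma+1}H\,dr,\qquad P_0(t):=\int_{3\rho}^{4\rho}r^{2\sigma+1}H\,dr,\\
S(t):=\int_0^{4\rho}\zeta^2r^{2\sigma+1}z_t^2\,dr .
\end{gather*}
Note that $r^{2\sigma+1}H$ is comparable to $W^2+r^2W_r^2$.

\step{STEP 1: Confinement to a ball of radius $O(\rho)$.}

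We show that, for large $K_1$ and $K_2$,
\begin{equation}\label{eq:s1}
\langle P_0\rangle\le Ce^{-2K_1}\langle P\rangle+Ce^{-3k}.
\end{equation}
Let $\Psi(r,t):=\Psi_0(r)+\vartheta(t)$, where $\Psi_0(r):=2kr+kr^2/2-\log(kr)$. If $K_1\ge3$ and $K_2\ge16$, then on $[\rho,2]\times I$
\begin{gather*}
0\le\Psi_0\le6k,\qquad k\le\Psi_0'\le4k,\qquad\Psi_0''=k+r^{-2},\\
\Psi_0''''\le k^2r^{-2},\qquad|\vartheta''|\le k^3 .
\end{gather*}
For $f$ compactly supported in this rectangle, $e^\Psi(\partial_t-\partial_r^2)(e^{-\Psi}f)$ is the sum of
\[
-f_{rr}-(\Psi_0'^2+\vartheta')f\qquad\text{and}\qquad f_t+2\Psi_0'f_r+\Psi_0''f .
\]
Integrating by parts, we find that twice the $L^2$ product of these two expressions equals
\[
\iint4\Psi_0''f_r^2+\big(4\Psi_0'^2\Psi_0''+\vartheta''-\Psi_0''''\big)f^2 .
\]
Therefore,
\begin{equation}\label{eq:carl2}
\iint(k+r^{-2})(f_r^2+k^2f^2)\le\iint\big|e^\Psi(\partial_t-\partial_r^2)(e^{-\Psi}f)\big|^2 .
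\end{equation}

Apply this to $f=e^\Psi\chi(r)\chi_0(t)W$, with standard cutoffs such that $\chi=1$ on $[2\rho,1]$ and $\chi_0=1$ on $I':=\{|t+\tau|\le\tau/4\}$. By \eqref{eq:W},
\[
q^2\le C(K_1^{-2}k^2r^{-2}+k^2).
\]
So the term with $q$ is absorbed by the left-hand side of \eqref{eq:carl2} if $K_1$ is large and $\tau$ is small. The cutoffs produce three further terms.
\begin{itemize}
\item The interval $[\rho,2\rho]$ contributes at most $C\rho^{-4}e^{2\Psi_0(2\rho)}\langle P\rangle$.
\item On $[1,2]$ we have $e^{2\Psi}\le e^{12k}$, while \eqref{eq:outer} gives $W^2+W_r^2\le C(\delta)e^{-16k}$. The contribution is at most $e^{-3k}$.
\item On $I\setminus I'$ we have $\vartheta\le-8k$, hence $e^{2\Psi}\le e^{-4k}$, and $|W|\le C\tau^{-a}$. The term with $\chi_0'$ contributes at most $e^{-3k}$.
\end{itemize}
Since $k\ge1/\rho$, the left-hand side of \eqref{eq:carl2} is at least
\[
c\rho^{-4}e^{2\Psi_0(3\rho)}\int_{I'}e^{2\vartheta}P_0\,dt .
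\]
Now $\Psi_0(3\rho)-\Psi_0(2\rho)\ge k\rho=K_1$. By \eqref{eq:zb}, the contribution of $I\setminus I'$ to $\langle P_0\rangle$ is at most $Ce^{-16k}$. This proves \eqref{eq:s1}.

\step{STEP 2: An estimate at a fixed time.}

We show that for $t\in I$
\begin{equation}\label{eq:s2}
P\le C(P_0+\rho^4S).
\end{equation}
By \eqref{eq:v},
\[
D^2z+2\sigma Dz+(p-1)L^{p-1}z=r^2z_t+O(z^2).
\]
As $p<p_{JL}$, both characteristic roots of the left-hand side have the real part $-\sigma$. Hence there is a positive definite quadratic form $\tilde H$ in $(z,Dz)$ such that $D\tilde H=-2\sigma\tilde H$ along solutions of the homogeneous linear equation. Consequently, for some $\delta_0=\delta_0(N,p)>0$,
\begin{equation}\label{eq:ode}
D(r^{2\sigma+1}\tilde H)\ge-Cr^{2\sigma+5}z_t^2\quad\text{wherever }H\le\delta_0 .
\end{equation}

Choose $r_1\in(3\rho,7\rho/2)$ with $r_1^{2\sigma+1}H(r_1)\le2P_0/\rho$. Integrating \eqref{eq:ode} inward from $r_1$, we obtain
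\begin{equation}\label{eq:ode2}
r^{2\sigma+1}H(r)\le C(\rho^{-1}P_0+\rho^3S)
\end{equation}
as long as $H\le\delta_0$ on $[r,r_1]$. If $H$ does not stay below $\delta_0$, let $r_2\le r_1$ be the largest radius with $H(r_2)\ge\delta_0$. Then \eqref{eq:ode2} holds at $r_2$. For $r\le r_2$, \eqref{eq:zb} gives
\[
r^{2\sigma+1}H(r)\le Cr_2^{2\sigma+1}\le C\delta_0^{-1}r_2^{2\sigma+1}H(r_2).
\]
So in either case \eqref{eq:ode2} is valid on all of $(0,r_1]$. Integrating it over this interval, we get \eqref{eq:s2}.

\step{STEP 3: Dissipation of the energy.}

We show that if $K_1^2/K_2$ is small enough, then
\begin{equation}\label{eq:s3}
\rho^4\langle S\rangle\le C\langle P_0\rangle+Ce^{-3k}.
\end{equation}
Let $F(z):=\int_L^{L+z}(v^p-L^{p-1}v)\,dv$. In the range \eqref{eq:zb}, $0\le F\le Cz^2$. Define
\[
E(t):=\int_0^{4\rho}\zeta^2r^{2\sigma-1}\Big(\frac{(Dz)^2}2-F(z)\Big)dr .
\]
Then $|E|\le C$, because $\sigma>0$. By \eqref{eq:v},
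\begin{equation}\label{eq:dE}
E'=-S-2\int\zeta\zeta'r^{2\sigma+1}z_rz_t\,dr\le-\frac S2+C\rho^{-4}P_0 .
\end{equation}
Equation \eqref{eq:v} also gives the Pohozaev identity
\[
\partial_r\Big(r^{2\sigma}\Big(\frac{(Dz)^2}2+F\Big)\Big)
=-2\sigma r^{2\sigma-1}\Big(\frac{(Dz)^2}2-F\Big)+r^{2\sigma+1}z_tDz .
\]
Multiply it by $\zeta^2$ and integrate. There is no boundary term at $r=0$. Using \eqref{eq:s2}, we find
\[
2\sigma|E|\le\sqrt{SP}+C\rho^{-2}P_0\le C(\rho^2S+\rho^{-2}P_0).
\]

Now multiply \eqref{eq:dE} by $e^{2\vartheta}$ and integrate over $I$. At the end points of $I$ we have $\vartheta=-32k$. On $I$ we have $|\vartheta'|\le128k^2/K_2=128\rho^{-2}K_1^2/K_2$. Thus
\[
\frac12\langle S\rangle\le C\rho^{-4}\langle P_0\rangle+C\frac{K_1^2}{K_2}\big(\langle S\rangle+\rho^{-4}\langle P_0\rangle\big)+Ce^{-64k},
\]
and \eqref{eq:s3} follows.

\step{STEP 4: Conclusion.}

Combining \eqref{eq:s2}, \eqref{eq:s3}, and \eqref{eq:s1}, we obtain
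\[
\langle P\rangle+\rho^4\langle S\rangle\le Ce^{-2K_1}\langle P\rangle+Ce^{-3k}.
\]
We fix $K_1$ so large that the first term on the right is absorbed, and then $K_2$ as required in Steps 1 and 3. Since $\vartheta\ge-1$ for $|t+\tau|\le\tau/k$, it follows that
\[
\int_{|t+\tau|\le\tau/k}(P+S)\,dt\le e^{-2k}
\]
for small $\tau$. The one-dimensional Sobolev inequality in $t$ then yields
\begin{equation}\label{eq:final}
\int_0^{3\rho}r^{2\sigma+1}z^2(r,-\tau)\,dr\le e^{-k}.
\end{equation}

Let $M_\tau:=\max_{r\le3\rho}u(r,-\tau)$. For $r\le\min\{3\rho,(L/2M_\tau)^{1/m}\}$ we have $z(r,-\tau)\le-L/2$. Hence \eqref{eq:final} implies
\[
\min\{3\rho,(L/2M_\tau)^{1/m}\}^{2\sigma+2}\le Ce^{-k}.
\]
As $\rho=K_1/k$, the minimum cannot be $3\rho$ when $\tau$ is small. Therefore
\[
M_\tau\ge c\exp\Big(\frac{mK_2}{(2\sigma+2)\tau}\Big)
\]
for all small $\tau$. Undoing the scalings, we get \eqref{eq:gap} with $c_*=mK_2\delta^2/(2\sigma+2)$. Together with Proposition \ref{pr:profile}, this completes the proof of Theorem \ref{thm:gap}.

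\subsection{Solutions on the whole space}

\begin{proof}[Proof of Corollary \ref{co:cauchy}]
Suppose that the conclusion fails. By Lemma \ref{le:univ}, $(T-t)^au$ is bounded for $r\ge1$, $t\ge T/2$. So statement (i) of Theorem \ref{thm:gap} fails for every $R\ge2$. Hence all radii $r>0$ are regular and $u(\cdot,T)=\phi_\infty$.

We claim that $(T-t)^a\sup_{r\ge1}u(r,t)\to0$ as $t\to T$. Otherwise there are $\eta>0$, $t_k\to T$, and $|x_k|\ge1$ with $u(x_k,t_k)\ge\eta(T-t_k)^{-a}$. By the gradient bound in Lemma \ref{le:univ}, $u(\cdot,t_k)\ge\frac\eta2(T-t_k)^{-a}$ in a ball of radius $c\sqrt{T-t_k}$ centered at $x_k$. Comparison with the linear heat equation gives $u(x_k,T)\ge c(T-t_k)^{-a}\to\infty$. This contradicts $\phi_\infty(x_k)\le L$.

Thus, given $\epsilon>0$, we have $u_t-\Delta u\le\epsilon u/(T-t)$ for $r>1$ and $t$ near $T$. Since $u$ is bounded at $r=1$, the maximum principle gives $u\le C(T-t)^{-\epsilon}$ for $r\ge1$. With $\epsilon=a/2$, the coefficient $u^{p-1}\le C(T-t)^{-1/2}$ is integrable in time. A second application of the maximum principle shows that $u$ is bounded for $r\ge1$ and $t$ near $T$.

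So $U:=u-\phi_\infty$ is bounded in this exterior region, satisfies $|U_t-\Delta U|\le C|U|$, and vanishes at $t=T$. By the backward uniqueness theorem of \cite{ESS}, $U=0$ for $r>2$ and $t$ near $T$. As $u$ is analytic in $r$, we conclude that $u(\cdot,t)\equiv\phi_\infty$ for such $t<T$. This is impossible for a classical solution.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CP} X.-Y. Chen and P. Pol\'a\v cik, \emph{Asymptotic periodicity of positive solutions of reaction diffusion equations on a ball}, J. Reine Angew. Math. \textbf{472} (1996), 17--51.

\bibitem{Co} C. Collot, \emph{Nonradial type II blow up for the energy-supercritical semilinear heat equation}, Anal. PDE \textbf{10} (2017), 127--252.

\bibitem{DLMWZ} M. del Pino, C.-C. Lai, M. Musso, J. Wei, and Y. Zhou, \emph{New type II finite time blow-up for the energy supercritical heat equation}, arXiv:2006.00716.

\bibitem{DMW} M. del Pino, M. Musso, and J. Wei, \emph{Geometry driven type II higher dimensional blow-up for the critical heat equation}, arXiv:1710.11461.

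\bibitem{DMWZ} M. del Pino, M. Musso, J. Wei, and Y. Zhou, \emph{Collapsing-tube type II blow-up for the energy-supercritical heat equation}, arXiv:2607.16733.

\bibitem{Es} L. Escauriaza, \emph{Carleman inequalities and the heat operator}, Duke Math. J. \textbf{104} (2000), 113--127.

\bibitem{ESS} L. Escauriaza, G. Seregin, and V. \v Sver\'ak, \emph{Backward uniqueness for parabolic equations}, Arch. Ration. Mech. Anal. \textbf{169} (2003), 147--157.

\bibitem{FMP} M. Fila, H. Matano, and P. Pol\'a\v cik, \emph{Immediate regularization after blow-up}, SIAM J. Math. Anal. \textbf{37} (2005), 752--776.

\bibitem{GK87} Y. Giga and R. V. Kohn, \emph{Characterizing blowup using similarity variables}, Indiana Univ. Math. J. \textbf{36} (1987), 1--40.

\bibitem{GK89} Y. Giga and R. V. Kohn, \emph{Nondegeneracy of blowup for semilinear heat equations}, Comm. Pure Appl. Math. \textbf{42} (1989), 845--884.

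\bibitem{HV} M. A. Herrero and J. J. L. Vel\'azquez, \emph{Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{319} (1994), 141--145.

\bibitem{LMR} B. Laroche, P. Martin, and P. Rouchon, \emph{Motion planning for the heat equation}, Internat. J. Robust Nonlinear Control \textbf{10} (2000), 629--643.

\bibitem{LR} C. Laurent and L. Rosier, \emph{Exact controllability of semilinear heat equations in spaces of analytic functions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{37} (2020), 1047--1073.

\bibitem{MM04} H. Matano and F. Merle, \emph{On nonexistence of type II blowup for a supercritical nonlinear heat equation}, Comm. Pure Appl. Math. \textbf{57} (2004), 1494--1541.

\bibitem{MM09} H. Matano and F. Merle, \emph{Classification of type I and type II behaviors for a supercritical nonlinear heat equation}, J. Funct. Anal. \textbf{256} (2009), 992--1064.

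\bibitem{MZ} F. Merle and H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. \textbf{51} (1998), 139--196.

\bibitem{Mi} N. Mizoguchi, \emph{Nonexistence of type II blowup solution for a supercritical heat equation}, J. Differential Equations \textbf{250} (2011), 26--32.

\bibitem{PQ1} P. Pol\'a\v cik and P. Quittner, \emph{On the multiplicity of self-similar solutions of the semilinear heat equation}, Nonlinear Anal. \textbf{191} (2020), 111639.

\bibitem{PQ2} P. Pol\'a\v cik and P. Quittner, \emph{Entire and ancient solutions of a supercritical semilinear heat equation}, arXiv:1907.07873.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, and Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations}, Indiana Univ. Math. J. \textbf{56} (2007), 879--908.

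\bibitem{Qu} P. Quittner, \emph{Optimal Liouville theorems for superlinear parabolic problems}, Duke Math. J. \textbf{170} (2021), 1113--1136.

\bibitem{QS} P. Quittner and Ph. Souplet, \emph{Superlinear parabolic problems. Blow-up, global existence and steady states}, 2nd ed., Birkh\"auser, Cham, 2019.

\bibitem{QS26} P. Quittner and Ph. Souplet, \emph{Oscillatory blow-up and gradient estimates for semilinear heat equations}, arXiv:2608.14257.

\bibitem{SS} J.-C. Saut and B. Scheurer, \emph{Unique continuation for some evolution equations}, J. Differential Equations \textbf{66} (1987), 118--139.

\bibitem{Se} Y. Seki, \emph{Type II blow-up mechanisms in a semilinear heat equation with critical Joseph--Lundgren exponent}, J. Funct. Anal. \textbf{275} (2018), 3380--3456.

\bibitem{Ty} A. Tychonoff, \emph{Th\'eor\`emes d'unicit\'e pour l'\'equation de la chaleur}, Mat. Sb. \textbf{42} (1935), 199--216.

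\bibitem{Wa} W. Walter, \emph{An elementary proof of the Cauchy--Kowalevsky theorem}, Amer. Math. Monthly \textbf{92} (1985), 115--126.

\end{thebibliography}

\end{document}
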